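\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\de}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\mn}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ti}{\tilde}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sa}{\mathsf{a}}
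\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[The Chern-Ricci flow on Oeljeklaus-Toma manifolds]{Smooth collapsing of the Chern-Ricci flow on Oeljeklaus-Toma manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E30, 53C55, 32W20, 32J18, 35B27}
\keywords{Chern-Ricci flow, Oeljeklaus-Toma manifold, leafwise Monge-Amp\`ere equation, Gromov-Hausdorff convergence}

\begin{abstract}
We determine the long time behavior of the normalized Chern-Ricci flow on every Oeljeklaus-Toma (OT-) manifold, for every initial Hermitian metric. The flow converges in $C^\infty$, at the optimal rate $e^{-t}$, to a closed semipositive form, and in the Gromov-Hausdorff sense to a torus with a Hessian metric. The limit depends on the initial metric and need not be flat. The Chern curvature is bounded, of order $e^{t/2}$, or of order $e^{t}$, according to the torsion of the initial metric. On the Inoue surfaces $S_M$ this proves the conjectured smooth convergence for Gauduchon metrics, and disproves the conjectures that the limit is independent of the initial metric and that the curvature stays bounded.
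\end{abstract}
\maketitle

\section{Introduction}\label{s1}

The Chern-Ricci flow deforms a Hermitian metric by its Chern-Ricci form $\mathrm{Ric}(\omega)=-\ddb\log\det g$, and so extends the K\"ahler-Ricci flow to arbitrary complex manifolds. It first appeared in the work of Gill \cite{gill}, and its general theory is due to Tosatti and Weinkove \cite{twjdg,twsurf}; see \cite{twy} for elliptic surfaces and \cite{survey} for a survey.

Among surfaces of Class VII, the flow is best understood on Inoue surfaces. Fang, Tosatti, Weinkove and Zheng \cite{ftwz} proved that, after a conformal change of the initial metric, the normalized flow converges uniformly to a multiple of the Poincar\'e form and collapses the surface to a circle. Angella and Tosatti \cite{at} obtained this for all Gauduchon metrics. They also proved smooth convergence with bounded curvature in the $\de\ov\de$-class of the Tricerri-Vaisman metric. Conjecture 4.5 of \cite{survey} predicts that for every initial Hermitian metric (1) the same uniform convergence holds, (2) the convergence is smooth, and (3) the curvature is bounded.

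Oeljeklaus-Toma (OT-) manifolds \cite{ot} are compact quotients $M$ of $\h^s\times\C^r$, where $\h$ is the upper half plane and $s,r\geq1$. For $s=r=1$ they are Inoue surfaces of type $S_M$. Problem 3 of \cite[Section 4]{ftwz} asks how the flow behaves on them. For $r=1$, Zheng \cite{zheng} proved uniform convergence and collapsing to a flat torus after an initial conformal change, as well as H\"older convergence in one special $\de\ov\de$-class. For $r>1$, the only result we know of is that of Fusi and Vezzoni \cite{fv}, on left-invariant metrics.

In this paper we allow all $s$, all $r$ and all initial metrics. Write $z_i=x_i+\mn y_i$ for the coordinates of $\h^s$ and $w_a$ for those of $\C^r$. The map $(z,w)\mapsto y$ induces a fibration $p:M\to\T^s$, and we regard functions on $\T^s$ as functions on $M$ or on $\h^s$. The closed form
\[
\alpha=\mn\sum_{i=1}^s\frac{dz_i\wedge d\ov z_i}{4y_i^2}
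\]
descends to $M$ and represents $-c_1^{\rm BC}(M)$. Its kernel is a holomorphic foliation, whose \emph{leaves} are the images of the sets $\{z\}\times\C^r$. The normalized Chern-Ricci flow
\begin{equation}\label{crf}
\frac{\de}{\de t}\omega=-\mathrm{Ric}(\omega)-\omega,\qquad \omega|_{t=0}=\omega_0
\end{equation}
has a unique solution for all $t\geq 0$, by \cite[Theorem 1.2]{twjdg}.

\begin{thm}\label{thm1}
Let $M$ be any OT-manifold, let $\omega_0$ be any Hermitian metric on $M$, and let $\omega(t)$ solve \eqref{crf}. There are a function $\phi\in C^\infty(\T^s)$ for which
\[
\omega_\infty=\alpha+\ddb\phi
\]
is a K\"ahler metric on $\h^s$, a smooth real $(1,1)$ form $\omega_1$ on $M$ which is positive along the leaves, and $\mu>0$, such that for every $k$
\begin{equation}\label{main}
\|\omega(t)-\omega_\infty-e^{-t}\omega_1\|_{C^k(M,\omega_0)}\leq C_ke^{-(1+\mu)t}.
\end{equation}
Furthermore, $(M,\omega(t))\to(\T^s,g_\phi)$ in the Gromov-Hausdorff sense, where
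\begin{equation}\label{gphi}
g_\phi=\frac12\sum_{i,j=1}^s\frac{\de^2\Phi}{\de y_i\de y_j}\,dy_i\,dy_j,\qquad \Phi=\phi-\sum_{i=1}^s\log y_i .
\end{equation}
\end{thm}

Thus $\omega(t)\to\omega_\infty$ smoothly, and the rate is exactly $e^{-t}$ because $\omega_1\neq0$. The limit is identified through a Calabi-Yau theorem along the leaves. Let $\beta$ be the standard leafwise flat form \eqref{beta}.

\begin{thm}\label{thm2}
For every Hermitian metric $\omega_0$ on $M$ there are $u\in C^\infty(M)$ and $h\in C^\infty(\T^s)$ such that $\omega_{\rm LF}=\omega_0+\ddb u$ is positive along the leaves and
\begin{equation}\label{lcy}
\alpha^s\wedge\omega_{\rm LF}^r=e^h\,\alpha^s\wedge\beta^r .
\end{equation}
The function $h$ is unique, and $u$ is unique up to adding a function on $\T^s$.
\end{thm}

We will show that $\omega_1=\omega_{\rm LF}$ along the leaves, and that $\phi$ is the unique solution of
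\begin{equation}\label{base}
(\alpha+\ddb\phi)^s=e^{\phi-h}\alpha^s,\qquad \alpha+\ddb\phi>0\ \text{ on }\h^s .
\end{equation}
This is an analogue of the generalized K\"ahler-Einstein equation of Song and Tian \cite{st}. If $r=1$, then $e^h$ is just the fiberwise average of $(\alpha^s\wedge\omega_0)/(\alpha^s\wedge\beta)$.

\begin{cor}\label{cor}
{\rm (i)} We have $\omega_\infty=\alpha$ if and only if $h$ is constant, and then $g_\phi$ is flat. This happens for all metrics in the $\de\ov\de$-class of a suitable conformal multiple of any given Hermitian metric. When $s=r=1$ it happens for all Gauduchon metrics.

{\rm (ii)} Every $\phi\in C^\infty(\T^s)$ with $\alpha+\ddb\phi>0$ on $\h^s$ arises from some $\omega_0$. If $s\geq2$, some of the limits $(\T^s,g_\phi)$ are not flat.
\end{cor}

Part (i) extends \cite[Theorem 1.1]{zheng} to all $r$ and from $C^0$ to $C^\infty$. Part (ii) shows that the limit does change when the conformal change is dropped.

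We also determine the growth of the Chern curvature. Let indices $i,j$ refer to $z$ and $a,b,c$ to $w$, and let $T_{ia\ov c}=\de_i(g_0)_{a\ov c}-\de_a(g_0)_{i\ov c}$ be the mixed torsion components of $\omega_0$ on $\h^s\times\C^r$.

\begin{thm}\label{thm3}
Put $\mathcal R(t)=\sup_M|\mathrm{Rm}(\omega(t))|_{\omega(t)}$. The following holds for large $t$.
\begin{enumerate}
\item[(i)] If $\omega_0$ is not K\"ahler on some leaf, then $C^{-1}e^t\leq\mathcal R(t)\leq Ce^t$.
\item[(ii)] If $\omega_0$ is K\"ahler on all leaves and some $T_{ia\ov c}$ depends on $w$, then $C^{-1}e^{t/2}\leq\mathcal R(t)\leq Ce^{t/2}$.
\item[(iii)] In the remaining case, $\mathcal R(t)\leq C$.
\end{enumerate}
When $s=r=1$, case {\rm (ii)} occurs for some Gauduchon metrics.
\end{thm}

So part (1) of \cite[Conjecture 4.5]{survey} is false, and part (3) is false even for Gauduchon metrics. When $s=r=1$, part (2) holds as stated for Gauduchon metrics, and for all metrics once the limit is corrected. The Inoue surfaces $S^\pm$ are not OT-manifolds and are not treated here.

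The main difficulty is Theorem \ref{thm2}. For $r=1$ equation \eqref{lcy} is linear and can be solved by Fourier series, as Angella and Tosatti \cite{at} did on surfaces. For $r>1$ it is a Monge-Amp\`ere equation on noncompact non-K\"ahler leaves, with no transverse ellipticity. We treat it as the corrector equation of a quasiperiodic homogenization problem. For linear equations in divergence form, such correctors were constructed by Kozlov \cite{kozlov}; see also \cite{agk}. We borrow the use of the Alexandrov maximum principle from B\l ocki \cite{blocki}, the iteration over scales from Avellaneda and Lin \cite{al}, and the uniqueness of the invariant density from Papanicolaou and Varadhan \cite{pv}. The same iteration gives the higher order estimates for the flow. There the stretching argument of \cite{gtz,at} does not suffice by itself, because the curvature may be unbounded.

\section{Oeljeklaus-Toma manifolds}\label{s2}

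We recall the construction from \cite{ot}. Let $K$ be a number field with real embeddings $\sigma_1,\dots,\sigma_s$ and non-real embeddings $\sigma_{s+1},\ov\sigma_{s+1},\dots,\sigma_m,\ov\sigma_m$, where $m=s+r$. Through $\sigma=(\sigma_1,\dots,\sigma_m)$, the ring of integers $O_K$ acts on $\h^s\times\C^r$ by translations, and the totally positive units act by multiplication. Let $U$ be a rank $s$ group of such units which $(\log\sigma_1,\dots,\log\sigma_s)$ maps onto a lattice of $\R^s$. Then
\[
M=(\h^s\times\C^r)/(U\ltimes O_K)=(\R_+^s\times X)/U,\qquad X=(\R^s\times\C^r)/\sigma(O_K).
\]
The real torus $X$ is the fiber of $p:M\to\T^s=\R_+^s/U$.

There are unique real numbers $q_{ai}$ with $|\sigma_{s+a}|^2\prod_i\sigma_i^{q_{ai}}=1$ on $U$, and $\sum_aq_{ai}=1$ since elements of $U$ have norm one. Hence the forms
\begin{equation}\label{beta}
\beta=\mn\sum_{a=1}^r\Big(\prod_{i=1}^sy_i^{q_{ai}}\Big)dw_a\wedge d\ov w_a,\qquad \Omega=\binom ms\alpha^s\wedge\beta^r
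\end{equation}
descend to $M$. The density of $\Omega$ is a constant multiple of $(y_1\cdots y_s)^{-1}$, so $\ddb\log\Omega=\alpha$.

We give $X$ its flat metric and its Haar probability measure. The leaves are the orbits of the action $\theta\mapsto\theta+w$ of $\C^r$ on $X$. For a function $f$ and a positive Hermitian matrix function $A$ on $X$, write
\[
Hf=(f_{a\ov b})_{a,b=1}^r,\qquad \Delta f=\tr Hf,\qquad L_Af=\tr(A\,Hf).
\]
Euclidean balls centered at the origin are denoted by $B_R$.

\begin{lem}\label{dioph}
{\rm (i)} Each $f\in C^\infty(X)$ of mean zero equals $\Delta v$ for a unique smooth $v$ of mean zero, and $\|v\|_{C^k}\leq C_k\|f\|_{C^{k+k_0}}$ with $k_0$ fixed. The same holds for $L_A$ with $A$ constant, locally uniformly in $A>0$.

{\rm (ii)} For $f\in C^0(X)$ we have $\fint_{B_R}f(\theta+w)\,dw\to\int_Xf$ uniformly in $\theta$ as $R\to\infty$. The action of $\C^r$ is ergodic, and every leaf is dense in $X$.
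\end{lem}

\begin{proof}
The characters of $X$ are $\exp2\pi\mn\big(\sum_i\sigma_i(n)x_i+2\mathrm{Re}\sum_a\sigma_{s+a}(n)w_a\big)$, with $n$ in the inverse different of $K$. The corresponding eigenvalue of $-\Delta$ is $4\pi^2\sum_a|\sigma_{s+a}(n)|^2$. The norms of the nonzero elements of a fractional ideal are bounded away from zero, so for $n\neq0$ this eigenvalue is at least $c|\sigma(n)|^{-s/r}$. This gives (i). In particular no nontrivial character is constant on $\C^r$, which gives (ii).
\end{proof}

The following form of the second order estimate will be used along the leaves, on the base, and for the flow.

\begin{lem}\label{c2}
Let $\hat\omega$ and $\omega=\hat\omega+\ddb\Psi$ be Hermitian metrics in dimension $n$. Suppose that $C_0$ bounds $|\Psi|$, the curvature and torsion of $\hat\omega$, and the first covariant derivatives of this torsion. Put $S=\tr_{\hat\omega}\omega$ and $F=\log(\omega^n/\hat\omega^n)$. There are a constant $C$ and a smooth function $\zeta$ on $[-C_0,C_0]$ with $1\leq-\zeta'\leq C$, depending only on $n$ and $C_0$, such that $P=\log S+\zeta(\Psi)$ satisfies
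\begin{equation}\label{c2ineq}
\Delta_\omega P\geq S^{-1}\Delta_{\hat\omega}F+\tr_\omega\hat\omega-C
\end{equation}
at each of its critical points where $S\geq C$. In particular, if $P$ attains its supremum, $|F|\leq C_0$ and $\Delta_{\hat\omega}F\geq-C_0$, then $\omega$ and $\hat\omega$ are uniformly equivalent.
\end{lem}

\begin{proof}
The pointwise computation \cite[Proposition 3.1]{twjdg}, with $g_0=\hat g$ and with $\de_tg$ read as $\de\ov\de\log\det g$, gives
\[
\Delta_\omega\log S\geq S^{-1}\Delta_{\hat\omega}F-C_1S^{-1}(\tr_\omega\hat\omega)^{1/2}|\de\log S|_\omega-C_1\tr_\omega\hat\omega
\]
wherever $S\geq1$. Following Phong and Sturm \cite{ps}, let $\zeta(x)=-(C_1+2)x+(x+C_0+1)^{-1}$. Then $\zeta''\geq c>0$ and
\[
\Delta_\omega\zeta(\Psi)=|\zeta'|(\tr_\omega\hat\omega-n)+\zeta''|\de\Psi|^2_\omega .
\]
At a critical point $\de\log S=-\zeta'\de\Psi$. So the gradient term in the first inequality is at least $-\zeta''|\de\Psi|_\omega^2-CS^{-2}\tr_\omega\hat\omega$, and \eqref{c2ineq} follows for large $S$.

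For the last assertion, at a maximum of $P$ either $S$ or $\tr_\omega\hat\omega$ is bounded. Since $|F|\leq C_0$, in both cases $S$ is bounded there, and hence everywhere. The bound on $F$ then gives the lower bound for $\omega$.
\end{proof}

We use the name \emph{Evans-Krylov estimates} for the following standard fact \cite{twwy,chu}, which includes the Schauder bootstrap. Let $\Psi$ be a bounded smooth solution of an elliptic or parabolic complex Monge-Amp\`ere equation on a ball or cylinder. If the reference metric and the data are bounded with all derivatives, and $\hat\omega+\ddb\Psi$ is uniformly equivalent to the Euclidean metric, then all derivatives of $\Psi$ are bounded in the interior.

We end this section with the equation for the metric on $\T^s$. It is a real Monge-Amp\`ere equation on a compact Hessian manifold, of the kind solved in \cite{cy,del}.

\begin{lem}\label{baselem}
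For each $h\in C^\infty(\T^s)$, equation \eqref{base} has a unique solution $\phi\in C^\infty(\T^s)$.
\end{lem}

\begin{proof}
Replace $h$ by $\nu h$ with $0\leq\nu\leq1$; for $\nu=0$ we have the solution $\phi=0$. The linearization is an invertible elliptic operator on $\T^s$. The maximum principle gives uniqueness and $|\phi|\leq\sup|h|$. Lemma \ref{c2} applies on $\h^s$ with $\hat\omega=\alpha$, because $P$ descends to $\T^s$ and $\Delta_\alpha\phi\geq-s$. The Evans-Krylov estimates complete the continuity method.
\end{proof}

\section{The Monge-Amp\`ere equation along the leaves}\label{s3}

Let $g=((g_0)_{a\ov b})$, a smooth positive matrix function on $\R^s_+\times X$. We will obtain Theorem \ref{thm2} by letting $\ep\to0$ in
\begin{equation}\label{eps}
\log\det G=\ep u,\qquad G=g+Hu>0,\qquad 0<\ep\leq1 .
\end{equation}
In this section $y$ ranges over an arbitrary fixed compact box. Constants are independent of $y$ and $\ep$ unless we say otherwise.

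For $0<\kappa\leq1$ let $J_\kappa$ be a standard even mollifier on $X$, supported in the ball of radius $\kappa$. By Lemma \ref{dioph} there is $D>0$ such that
\begin{equation}\label{JQ}
J_\kappa=1+\Delta Q_\kappa,\qquad \|Q_\kappa\|_{C^1}\leq C\kappa^{-D}.
\end{equation}
We fix $\gamma=1/(4D+4)$. Let $\cX^k$ be the Banach space of continuous functions $f$ on $X$ for which
\[
|f|_k=\sup_{\theta\in X}\|f(\theta+\cdot)\|_{C^{k,1/2}(B_1)}<\infty,\qquad B_1\subset\C^r.
\]
By interpolation, the leafwise derivatives of order at most $k$ of such a function are continuous on $X$.

\begin{lem}\label{exist}
Equation \eqref{eps} has a unique solution $u=u^\ep\in C^\infty(\R_+^s\times X)$. On each fiber,
\begin{equation}\label{lip}
\|\ep u\|_{C^1(X)}\leq C,\qquad \osc_X(\ep u)\leq C\ep^{4\gamma}.
\end{equation}
\end{lem}

\begin{proof}
The maximum principle on $X$ gives uniqueness in $\cX^2$ and $|\ep u|\leq C$. For positive $A$ with entries in $\cX^0$, the operator $L_A-\ep:\cX^2\to\cX^0$ is invertible. Indeed, $\Delta-\ep$ is inverted by leafwise convolution with a Bessel kernel. The bound $\ep\sup|v|\leq\sup|(L_A-\ep)v|$ and the Schauder estimates then allow us to deform the identity matrix to $A$.

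So the implicit function theorem applies at any solution $u\in\cX^2$. The data $g(y,\cdot+\xi)\in\cX^0$ depend smoothly on $(y,\xi)$, and by uniqueness the corresponding solution is $u(y,\cdot+\xi)$. Evaluating at a point shows that $u$ is smooth in all variables.

Let $\xi$ be a constant unit vector field on $X$, and choose $C_1$ with $\de_\xi g\leq C_1g$. Then
\[
L_{G^{-1}}(\de_\xi u-C_1u)=\ep\de_\xi u+\tr\big(G^{-1}(C_1g-\de_\xi g)\big)-C_1r\geq\ep\de_\xi u-C_1r .
\]
Evaluating at a maximum of $\de_\xi u-C_1u$ proves the first bound in \eqref{lip}. Next, $\Delta u\geq-C$ and $\int_X\Delta u=0$, so $\|\Delta u\|_{L^1(X)}\leq C$. Convolving on $X$, we get $|J_\kappa*u-\int_Xu|=|Q_\kappa*\Delta u|\leq C\kappa^{-D}$. Hence $\osc(\ep u)\leq C(\kappa+\ep\kappa^{-D})$, and we take $\kappa=\ep^{4\gamma}$.

For existence, fix $\ep$ and join the identity matrix, for which $u=0$, to $g$ by a segment. Openness was shown above. Lemma \ref{c2}, on the leaf through a maximum of $P$ over $X$, and the Evans-Krylov estimates bound all leafwise derivatives of $u$ in terms of $\ep$. Together with \eqref{lip} this gives closedness.
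\end{proof}

The next lemma is the key estimate. Although we have no bound for $\osc u$ yet, it shows that the equation is elliptic along the leaves uniformly in $\ep$. Define
\[
E(R)=R^{-2}\sup_{\theta\in X}\ \inf_{\ell}\ \sup_{w\in B_R}|u(\theta+w)-\ell(w)|,
\]
where $\ell$ runs over the real affine functions on $\C^r$.

\begin{lem}\label{key}
We have $E(R)\leq CR^{-\gamma}$ for $R\geq1$. Moreover $C^{-1}\leq G\leq C$, and all leafwise derivatives of $G$ are uniformly bounded.
\end{lem}

\begin{proof}
\emph{Step 1: normalization.} No function $L_{G^{-1}}\chi$ with $\chi\in C^\infty(X)$ is everywhere positive. By the Hahn-Banach theorem there is a probability measure $\mathfrak m$ on $X$ which annihilates all these functions. Taking $\chi=u$ gives
\begin{equation}\label{mass}
\int\tr(G^{-1}g)\,d\mathfrak m=r .
\end{equation}
Thus the matrix $\int G^{-1}d\mathfrak m$ is bounded above. Its determinant is bounded below, since $\det^{1/r}$ is concave and $\det G\leq C$. After a linear change of $w$, bounded together with its inverse, we may assume that $\int G^{-1}d\mathfrak m$ is the identity. This adds a bounded constant to $\log\det G$. It changes \eqref{JQ} and the assertions of the lemma only by uniform constants.

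Let $\rho(w)=c\exp(-\sqrt{1+|w|^2})$ have integral one on $\C^r$, and let $\rho_R(w)=R^{-2r}\rho(w/R)$. Then $|\nabla^j\rho_R|\leq C_jR^{-j}\rho_R$. In this proof $*$ and $\nabla$ are leafwise, and $f_R=\rho_R*f$. Let $\Gamma$ be the radial solution of $\Delta\Gamma=\rho-\delta_0$ which vanishes at infinity. It is positive and decays exponentially. With $\Gamma_R(w)=R^{2-2r}\Gamma(w/R)$ we have
\begin{equation}\label{green}
f_R-f=\Gamma_R*\Delta f,\qquad \int\Gamma_R=CR^2,\qquad \Gamma_R\geq cR^{2-2r}\ \text{ on }B_R .
\end{equation}
At a scale $1\leq R\leq1/\ep$ we put $\kappa=R^{-4\gamma}$, $J=J_\kappa$ and $Q=Q_\kappa$. Then
\begin{equation}\label{kappa}
R^{-1}\|Q\|_{C^1}\leq C\kappa,\qquad \osc_X\log\det G\leq C\kappa .
\end{equation}

\emph{Step 2: we claim that}
\begin{equation}\label{sub}
\Delta u_R\geq-CR^{-4\gamma}\qquad\text{for }1\leq R\leq1/\ep .
\end{equation}
Fix $\theta_0$ with $\Delta u_R(\theta_0)\leq0$. As $Hu\geq-g$, we have $|Hu|\leq\Delta u+C$, and so $|Hu|_R(\theta_0)\leq C$. For a function $f$ on $X$ put
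\[
f^\sharp(\theta)=\int_{\C^r}f(\theta_0+w)\,\rho_R(w)\,J(\theta_0+w-\theta)\,dw .
\]
Integration by parts gives $1^\sharp=1+O(\kappa)$. The support condition on $J$ then gives $g^\sharp=g+O(\kappa)$. Summing over $c$, we have the identity
\[
u_{a\ov b}\Delta Q-Q_{a\ov b}\Delta u=\de_c(u_{a\ov b}Q_{\ov c})-\de_a(u_{c\ov b}Q_{\ov c})+\de_{\ov c}(u_{c\ov b}Q_a)-\de_{\ov b}(u_{c\ov c}Q_a).
\]
Apply it to $u(\theta_0+w)$ and $Q(\theta_0+w-\theta)$, multiply by $\rho_R$, and integrate by parts. By \eqref{kappa},
\begin{gather*}
(Hu)^\sharp=Hu_R(\theta_0)+H\chi+O(\kappa),\\
\chi(\theta)=\int\Delta u(\theta_0+w)\,\rho_R(w)\,Q(\theta_0+w-\theta)\,dw .
\end{gather*}
On the other hand, the arithmetic-geometric mean inequality and \eqref{kappa} give $\tr(G(\theta)^{-1}G(\theta'))\geq re^{-C\kappa}$ for all $\theta,\theta'$. Therefore $\tr(G^{-1}G^\sharp)\geq r-C\kappa$. Integrating against $\mathfrak m$ and using \eqref{mass}, we find
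\[
r-C\kappa\leq r+\Delta u_R(\theta_0)+C\kappa,
\]
which is \eqref{sub}.

\emph{Step 3: improvement of flatness.} Consider the property
\[
(*_R)\qquad E(R')\leq (R')^{-\gamma}\quad\text{for all }R'\geq R .
\]
We claim that, for $R$ larger than a uniform constant, $(*_R)$ implies
\begin{equation}\label{improve}
\sup|u_R-u|\leq CR^{2-\gamma-\gamma^2}.
\end{equation}
If $R>1/\ep$ this is clear from $|u|\leq C/\ep$, so let $R\leq1/\ep$. Comparing the best affine approximations on the balls $B_{2^kR}$, we find for each $\theta$ an affine $\ell$ such that
\begin{equation}\label{growth}
\hat u(w):=u(\theta+w)-\ell(w)\quad\text{satisfies}\quad|\hat u(w)|\leq C(R+|w|)^{2-\gamma}\ \text{ on }\C^r.
\end{equation}
Hence $|\Delta u_R|\leq C$, and so $|\Delta u|_R\leq C$. Put $N=R^{1+\gamma}$, so that $\kappa N^2=R^{2-2\gamma}$. The bound \eqref{growth} at scale $N$ gives $\sup|u_N-u|\leq CN^{2-\gamma}$.

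For the lower bound in \eqref{improve}, let $R'=\sqrt R$. By \eqref{green}, by \eqref{sub} at scale $R'$, and since $\Delta u\geq-C$,
\begin{equation}\label{lower}
u_R-u=\Gamma_R*\Delta u_{R'}+\Gamma_{R'}*(\Delta u-\Delta u_R)\geq-C_2R^{2-2\gamma}.
\end{equation}

For the upper bound we average over the almost periods of $g$. Set
\[
\av f(\theta)=Z^{-1}\int f(\theta+w)\rho_R(w)J(w)\,dw,\qquad Z=\int\rho_RJ=1+O(\kappa).
\]
Then $\av g=g+O(\kappa)$. By concavity and \eqref{kappa}, $(\det\av G)^{1/r}\geq(\det G)^{1/r}-C\kappa$. The kernels $\rho_R$ and $\rho_RJ$ are even, so both averages preserve affine functions. Moreover
\[
\Big|\int\hat u\,\rho_R\Delta Q\Big|\leq\Big|\int Q\rho_R\Delta\hat u\Big|+\int|\hat u|\,\big|\Delta(Q\rho_R)-\rho_R\Delta Q\big|\leq C\kappa R+C\kappa R^2 .
\]
It follows that
\begin{equation}\label{twoav}
|\av u-u_R|\leq C\kappa R^2 .
\end{equation}

Let $V=\av u-u$ attain its maximum over $X$ at $\theta_0$, and parametrize the leaf through $\theta_0$ by $\theta_0+w$. Choose an affine $\ell$ with $|u-\ell|\leq N^{2-\gamma}$ on $B_N$, and put
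\[
f=-V+C_3\kappa(u-\ell)+\kappa|w|^2 .
\]
If the uniform constant $C_3$ is large, then
\[
Hf=G-\av G+(\av g-g)+C_3\kappa(G-g)+\kappa\,\mathrm{Id}\leq(1+C_3\kappa)G-\av G .
\]
By Minkowski's determinant inequality, $(\det Hf)^{1/r}\leq C\kappa$ wherever $Hf\geq0$.

Once $N^\gamma\geq4C_3$, we have $f\geq f(0)+\kappa N^2/2$ on $\de B_N$. So for each $\xi\in\R^{2r}$ with $|\xi|<\kappa N/2$, the function $f-\xi\cdot w$ attains its minimum over $\ov{B_N}$ in the interior. Let $\Sigma$ be the set of all these minimum points. On $\Sigma$ the real Hessian $\nabla^2f$ is nonnegative, which implies $\det\nabla^2f\leq C(\det Hf)^2$ (see \cite{blocki}). The area formula gives
\[
c(\kappa N)^{2r}\leq\int_\Sigma\det\nabla^2f\leq C\kappa^{2r}|\Sigma|,
\]
that is, $|\Sigma|\geq cN^{2r}$. On $\Sigma$ we also have $f\leq f(0)+\kappa N^2/2$, hence $V\geq\max V-C\kappa N^2$.

By \eqref{lower} and \eqref{twoav}, the function $W=u_R-u+C_2R^{2-2\gamma}$ is nonnegative, and $W\geq\max W-CR^{2-2\gamma}$ on $\Sigma$. By \eqref{green}, $\Gamma_N*(u_R-u)=\Gamma_R*(u_N-u)$. Therefore
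\[
cN^2\big(\max W-CR^{2-2\gamma}\big)\leq(\Gamma_N*W)(\theta_0)\leq CR^2N^{2-\gamma}+CN^2R^{2-2\gamma}.
\]
Together with \eqref{lower}, this proves \eqref{improve}.

\emph{Step 4: conclusion.} Assume $(*_R)$ with $R$ large. Then \eqref{improve} holds at all scales $2^kR$. We have $u_R-u_{2R}=\rho_R*(u-u_{2R})-\rho_{2R}*(u-u_R)$, and $\nabla^ju_{2^kR}\to0$ as $k\to\infty$ for $j\geq1$. Summing over the scales gives
\begin{equation}\label{moll}
|\nabla^ju_R|\leq C_jR^{2-j-\gamma-\gamma^2},\qquad j\geq2 .
\end{equation}
By Taylor's formula and \eqref{improve}, $E(R)\leq CR^{-\gamma-\gamma^2}$. Since $E(R')\leq4E(R)$ for $R/2\leq R'\leq R$, we see that $(*_R)$ implies $(*_{R/2})$ whenever $R$ is at least a uniform constant $R_0$. As $u$ is bounded, $(*_R)$ holds for some $R$. Hence $(*_{R_0})$ holds, which gives the bound for $E$.

Now fix a uniform $R\geq R_0$ so large that $\hat g=g+Hu_R\geq g/2$, as \eqref{moll} allows. The function $\Psi=u-u_R$ is uniformly bounded and solves
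\[
\log\det(\hat g+H\Psi)=\ep\Psi+\ep u_R .
\]
Both $\hat g$ and $\ep u_R$ are uniformly bounded with all leafwise derivatives. Lemma \ref{c2}, applied on the leaf through a maximum of $P$ over $X$, and the Evans-Krylov estimates finish the proof.
\end{proof}

To differentiate across the leaves we need a linear estimate. We prove it in parabolic form, for use in Section \ref{s4} as well. Let $\cC_R=B_R\times(-R^2,0]\subset\R^d\times\R$, and let $\cP=\sa^{kl}\de_k\de_l-\de_\tau$ have smooth symmetric coefficients with $\Lambda^{-1}\leq\sa\leq\Lambda$. H\"older norms on cylinders are parabolic.

\begin{defn}
The operator $\cP$ is \emph{$\eta$-homogeneous at scale $R$} if there are a constant symmetric matrix $\ov\sa$ and smooth functions $\chi^{kl}$ on $\cC_R$ such that, for all $k,l$,
\[
R^{-2}|\chi^{kl}|+R^{-1}|\nabla\chi^{kl}|\leq\eta,\qquad \fint_{\cC_R}\big|\sa^{kl}+\cP\chi^{kl}-\ov\sa^{kl}\big|^{d+1}\leq\eta^{d+1}.
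\]
\end{defn}

\begin{lem}\label{AL}
For $0<\delta<1$ there is $\eta=\eta(d,\Lambda,\delta)>0$ with the following property. Let $R_1,R_2\geq2$, let $\|\sa\|_{C^{1/2}(\cC_2)}\leq\Lambda$, and let $\cP$ be $\eta$-homogeneous at each scale $R$ with $R_1\leq R\leq R_2$. If $v$ is smooth and $\cP v=f$ on $\cC_{R_2}$, then
\[
\|\nabla^2v\|_{C^{1/2}(\cC_1)}\leq CR_2^\delta\Big(R_2^{-2}\sup_{\cC_{R_2}}|v|+\sup_{\cC_{R_2}}|f|+\|f\|_{C^{1/2}(\cC_2)}\Big),
\]
where $C=C(d,\Lambda,\delta,R_1)$.
\end{lem}

\begin{proof}
We follow the scheme of \cite{al}. We use the Krylov-Safonov estimates, and the Alexandrov-Bakelman-Pucci-Krylov (ABP) estimate: if $\cP v\geq -f$ on a cylinder of unit size, then $\sup v$ exceeds the supremum over the parabolic boundary by at most $C\|f\|_{L^{d+1}}$. See \cite[Chapter VII]{lieb}.

Fix $R\in[R_1,R_2]$ and rescale so that $R=1$. First, $(2\Lambda)^{-1}\leq\ov\sa\leq2\Lambda$ if $\eta$ is small. Otherwise, for some unit vector $e$ and some sign, $\chi=\pm\chi^{kl}e_ke_l$ satisfies $\cP\chi\leq-(2\Lambda)^{-1}$ up to an error which is $O(\eta)$ in $L^{d+1}$. The ABP estimate for $c(1-|x|^2+\tau)-\chi$, with $c=c(d,\Lambda)$ small, then gives $c\leq C\eta$, a contradiction.

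Suppose that $\cP v=0$ and $|v|\leq1$ on $\cC_1$. Let $\ov v$ solve $\ov\sa^{kl}\ov v_{kl}=\de_\tau\ov v$ on $\cC_{1/2}$, with $\ov v=v$ on the parabolic boundary. By Krylov-Safonov, $v$ has a uniform modulus of continuity on $\ov{\cC_{1/2}}$, and hence so does $\ov v$. For small $\varrho>0$, on $\cC_{1/2-\varrho}$ we have
\[
\cP(\ov v+\chi^{kl}\ov v_{kl})=(\sa^{kl}+\cP\chi^{kl}-\ov\sa^{kl})\ov v_{kl}+2\sa(\nabla\chi^{kl},\nabla\ov v_{kl})+\chi^{kl}\cP\ov v_{kl},
\]
whose $L^{d+1}$ norm is at most $C(\varrho)\eta$. By the ABP estimate, $|v-\ov v|\leq o(1)+C(\varrho)\eta$ there, where $o(1)\to0$ as $\varrho\to0$. For $\lambda\leq1/4$, the function $\ov v$ is within $C\lambda^2$ of an affine function $\ell(x)$ on $\cC_\lambda$. Choosing $\lambda$, then $\varrho$, then $\eta$ small, we get $|v-\ell|\leq\frac12\lambda^{2-\delta}$ on $\cC_\lambda$.

For general $f$, first subtract from $v$ the solution with the same right side and zero boundary values, which is bounded by $\sup|f|$. Now scale back and use that $\cP\ell=0$. The quantity $e(R)=R^{\delta-2}\inf_\ell\sup_{\cC_R}|v-\ell|$ satisfies
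\[
e(\lambda R)\leq\tfrac12e(R)+CR^\delta\sup|f|,\qquad R_1\leq R\leq R_2 .
\]
By iteration, $e(R)\leq e(R_2)+CR_2^\delta\sup|f|$ for some $R\in[2,R_1/\lambda]$; if $R_2<R_1$ take $R=R_2$. The Schauder estimate for $v-\ell$ on $\cC_2$ completes the proof.
\end{proof}

Call a family of smooth positive Hermitian matrix functions $A$ on $X$ \emph{regular} if it satisfies two conditions. First, $A$, $A^{-1}$ and each leafwise derivative of $A$ are uniformly bounded. Second,
\begin{equation}\label{weyl}
\sup_{A}\ \sup_{\theta\in X}\fint_{B_R}|A(\theta+\xi+w)-A(\theta+w)|\,dw\longrightarrow0\qquad\text{as }|\xi|+R^{-1}\to0,\ \xi\in X .
\end{equation}

\begin{prop}\label{resolvent}
Given a regular family and $0<\delta<1$, there is $C_\delta$ such that
\[
|Hv|_0\leq C_\delta\,\ep^{-\delta}\,|(L_A-\ep)v|_0
\]
for all $A$ in the family, all $0<\ep\leq1$ and all $v\in C^\infty(X)$.
\end{prop}

\begin{proof}
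Write $L_A=\sa^{kl}\de_k\de_l$ in real coordinates on $\C^r$, and let $q=2r+1$. We claim that for each $\eta>0$ there is $R_1$ such that $L_A-\de_\tau$ is $\eta$-homogeneous at all scales $R\geq R_1$, for every $A$ and every center $\theta$.

Granting this, put $f=(L_A-\ep)v$. The maximum principle gives $\sup|\ep v|\leq\sup|f|$, and the Schauder estimates then give $|\ep v|_0\leq C|f|_0$. Lemma \ref{AL} with $R_2=2\ep^{-1/2}$, applied to $L_Av=f+\ep v$, yields the proposition.

Suppose that the claim fails along sequences $\sa_j$, $\theta_j$ and $R_j\to\infty$. Integrating \eqref{weyl} in $\theta$ shows that the family is precompact in $L^1(X)$, so we may assume that $\sa_j\to\sa$ in $L^1(X)$. The limit is uniformly elliptic and has bounded leafwise weak derivatives of all orders.

We show that the functions $\sa^{kl}\chi_{kl}+c$, with $\chi\in C^\infty(X)$ and $c\in\R$, are dense in $L^q(X)$ (cf. \cite{pv}). Let $\mathfrak n\in L^{q/(q-1)}(X)$ annihilate them, so that $\int_X\mathfrak n=0$ and $\de_k\de_l(\sa^{kl}\mathfrak n)=0$. By Fubini's theorem and elliptic regularity, on almost every leaf $\sa$ is smooth and $\mathfrak n$ is a smooth solution. Its positive part is a subsolution there. Thus $\de_k\de_l(\sa^{kl}\mathfrak n_+)$ is a nonnegative distribution on $X$. It annihilates the constants, so it is zero. Hence $\mathfrak n_+$ is also a smooth solution on almost every leaf. By the strong maximum principle it is positive or identically zero on each of these leaves. By ergodicity, $\{\mathfrak n>0\}$ has measure $0$ or $1$. Since $\int_X\mathfrak n=0$, we get $\mathfrak n=0$.

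We can therefore choose smooth $\chi^{kl}$ on $X$ and constants $\ov\sa^{kl}$, symmetric in $k,l$, such that the expressions
\[
Z^{kl}(\mathsf b)=\mathsf b^{kl}+\tr(\mathsf b\,\nabla^2\chi^{kl})-\ov\sa^{kl}
\]
satisfy $\|Z^{kl}(\sa)\|_{L^q(X)}\leq\eta/4$. Let $*$ denote convolution on $X$. For small fixed $\kappa$ we have $\|Z^{kl}(J_\kappa*\sa)\|_{L^q(X)}\leq\eta/3$. By \eqref{weyl}, if $\kappa$ is small and $j$ is large, the $L^q$ mean of $Z^{kl}(\sa_j)-Z^{kl}(J_\kappa*\sa_j)$ over $\theta_j+B_{R_j}$ is at most $\eta/3$. Finally, $J_\kappa*\sa_j\to J_\kappa*\sa$ uniformly. By Lemma \ref{dioph}(ii), the $L^q$ mean of $Z^{kl}(\sa_j)$ over $\theta_j+B_{R_j}$ is thus at most $\eta$ for large $j$. Since the $\chi^{kl}$ are fixed and $R_j\to\infty$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $G^\ep=g+Hu^\ep$. For positive matrices $G,G'$ put
\[
A(G,G')=\int_0^1(\nu G+(1-\nu)G')^{-1}d\nu,
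\]
so that $\log\det G-\log\det G'=\tr(A(G,G')(G-G'))$.

We first check that the matrices $G^\ep(y,\cdot)$ form a regular family. Let $v=u^\ep(\cdot+\xi)-u^\ep$ and $A=A(G^\ep(\cdot+\xi),G^\ep)$. By Lemma \ref{key}, $L_A$ is uniformly elliptic on the leaves, and by \eqref{lip}, $|L_Av|\leq C|\xi|$. Lin's estimate (\cite{lin}, \cite[Proposition 7.4]{cc}) says that, for some $q_0\in(0,1)$ and $C$ depending only on the dimension and the ellipticity,
\[
\Big(\fint_{B_R}|\nabla^2v|^{q_0}\Big)^{1/q_0}\leq C\Big(R^{-2}\inf_\ell\sup_{B_{2R}}|v-\ell|+\sup_{B_{2R}}|L_Av|\Big).
\]
By Lemma \ref{key} the right side is at most $C(R^{-\gamma}+|\xi|)$, for any center. As $Hv$ is bounded, \eqref{weyl} follows. Consequently $(G^\ep)^{-1}$ and $A(G^\ep,G^{\ep/2})$ also form regular families.

Let $\de^I$ be a derivative of order $k\geq1$ in all the variables $(y,\theta)$. Differentiating \eqref{eps} expresses $(L_{(G^\ep)^{-1}}-\ep)\de^Iu^\ep$ as a polynomial in the entries of $(G^\ep)^{-1}$, of $\de^Ig$, and of the derivatives of $G^\ep$ of order less than $k$. By Proposition \ref{resolvent} and induction on $k$,
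\[
|\de^IG^\ep|_0\leq C_{k,\delta}\,\ep^{-\delta}\qquad\text{for every }\delta>0 .
\]
By Lemma \ref{dioph}, the function $\mathring u^\ep=u^\ep-\int_Xu^\ep$ satisfies $\|\mathring u^\ep\|_{C^k}\leq C_{k,\delta}\ep^{-\delta}$ for all $k$ and $\delta>0$, where the norm includes derivatives in $y$.

Now let $v=\mathring u^\ep-\mathring u^{\ep/2}$ and $A=A(G^\ep,G^{\ep/2})$. Then
\[
L_Av=\ep\mathring u^\ep-\tfrac\ep2\mathring u^{\ep/2}+c(y).
\]
Evaluating at a maximum and a minimum of $v$ on the fiber gives $|c(y)|\leq C\ep^{1-\delta}$. Hence $|(L_A-\ep)v|_0\leq C\ep^{1-\delta}$, and Proposition \ref{resolvent} gives $|\Delta v|\leq C\ep^{1-2\delta}$. Interpolating with the bounds for higher derivatives and using Lemma \ref{dioph}, we obtain $\|v\|_{C^k}\leq C_k\ep^{1/2}$ for all $k$.

So along $\ep=2^{-j}$ the functions $\mathring u^\ep$ converge in $C^\infty_{\rm loc}(\R_+^s\times X)$ to a function $u$. The matrix $G=g+Hu$ is positive by Lemma \ref{key}. Its determinant depends only on $y$, because $\log\det G^\ep-\ep\mathring u^\ep$ does.

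Let $u'$ be another function with these two properties, and $G'=g+Hu'$. Then $L_{A(G,G')}(u-u')$ depends only on $y$, so it vanishes by the maximum principle. The strong maximum principle and the density of the leaves show that $u-u'$ depends only on $y$. In particular the solution with zero fiberwise mean is unique, hence $U$-invariant. It descends to $M$, and \eqref{lcy} defines $h\in C^\infty(\T^s)$.
\end{proof}

From now on $u$ and $G=g+Hu$ denote this solution, and $L=L_{G^{-1}}$. The operator $L$ descends to $M$.

\begin{prop}\label{linear}
For each $f\in C^\infty(\R_+^s\times X)$ there is a unique smooth $v$ with zero fiberwise mean such that $Lv-f$ depends only on $y$. If $f$ descends to $M$, so does $v$.
\end{prop}

\begin{proof}
As in Lemma \ref{exist}, $(L-\ep)v^\ep=f$ has a smooth solution. The family $G^{-1}(y,\cdot)$ is regular, since $G$ is smooth. Differentiating the equation and using Proposition \ref{resolvent} inductively gives $\|\mathring v^\ep\|_{C^k}\leq C_{k,\delta}\ep^{-\delta}$. Also $L(\mathring v^\ep-\mathring v^{\ep/2})=\ep\mathring v^\ep-\frac\ep2\mathring v^{\ep/2}+c(y)$. Convergence, uniqueness and invariance now follow exactly as in the preceding proof.
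\end{proof}

\section{The Chern-Ricci flow on OT-manifolds}\label{s4}

Since $\ddb\log\Omega=\alpha$, the solution of \eqref{crf} is $\omega=e^{-t}\omega_0+(1-e^{-t})\alpha+\ddb\varphi$, where
\begin{equation}\label{cma}
\de_t\varphi=\log\frac{e^{rt}\omega^m}{\Omega}-\varphi,\qquad\varphi(0)=0 .
\end{equation}
Take $u$ and $h$ from Theorem \ref{thm2} and $\phi$ from Lemma \ref{baselem}, and let $\omega_\infty=\alpha+\ddb\phi$. We look for an approximate solution
\[
\ti\varphi=\phi+e^{-t}(u+\phi_1+c_1t)+e^{-2t}u_2,\qquad \phi_1\in C^\infty(\T^s),\ c_1\in\R,\ u_2\in C^\infty(M).
\]
The corresponding reference form is
\begin{equation}\label{ref}
\ti\omega=\omega_\infty+e^{-t}\omega_1+e^{-2t}\ddb u_2,\qquad\omega_1=\omega_{\rm LF}-\alpha+\ddb\phi_1 .
\end{equation}
Along the leaves $\omega_1$ has matrix $G$. So $\ti\omega$ is a Hermitian metric for $t\geq t_0$, if $t_0$ is large.

\begin{lem}\label{approx}
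One can choose $\phi_1$, $c_1$ and $u_2$ so that the error
\[
\cE=\log\frac{e^{rt}\ti\omega^m}{\Omega}-\ti\varphi-\de_t\ti\varphi
\]
is $O(e^{-2t})$, together with all its space and time derivatives.
\end{lem}

\begin{proof}
Since $\omega_\infty^{s+1}=0$, the ratio $e^{rt}\ti\omega^m/\Omega$ is a polynomial in $e^{-t}$ with smooth coefficients. Its constant term is $\binom ms\omega_\infty^s\wedge\omega_{\rm LF}^r/\Omega=e^\phi$, by \eqref{lcy} and \eqref{base}. The coefficient of $e^{-t}$ is
\[
\frac{r\binom ms\omega_\infty^s\wedge\omega_1^{r-1}\wedge\ddb u_2+\binom m{s-1}\omega_\infty^{s-1}\wedge\omega_1^{r+1}}{\Omega}=e^\phi\,(Lu_2+\Delta_\infty\phi_1+f_1).
\]
Here $\Delta_\infty$ is the Laplacian of $\omega_\infty$ on $\h^s$, and $f_1\in C^\infty(M)$ does not depend on $\phi_1$ or $u_2$. Also $\ti\varphi+\de_t\ti\varphi=\phi+c_1e^{-t}-e^{-2t}u_2$. It therefore suffices to solve $Lu_2+\Delta_\infty\phi_1+f_1=c_1$.

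By Proposition \ref{linear} we can choose $u_2$ with $Lu_2+f_1\in C^\infty(\T^s)$. On $\T^s$ the operator $\Delta_\infty$ is elliptic of index zero. By the maximum principle, its kernel consists of the constants and its range does not contain $1$. Hence $\phi_1$ and $c_1$ exist.
\end{proof}

Put $\Psi=e^t(\varphi-\ti\varphi)$ and $F=\log(\omega^m/\ti\omega^m)$. Then \eqref{cma} becomes
\begin{equation}\label{psi}
\omega=\ti\omega+e^{-t}\ddb\Psi,\qquad e^{-t}\de_t\Psi=F+\cE .
\end{equation}

We introduce rescaled charts on the universal cover. Fix a large time $t_1$, put $R=e^{t_1/2}$, and fix a point $(z^0,w^0)$. Let
\begin{equation}\label{chart}
z=z^0+z'/R,\qquad w=w^0+w',\qquad t=t_1+\tau/R^2 .
\end{equation}
The cylinders $\cC_\varrho$ will refer to the variables $(z',w',\tau)$. All estimates below are uniform in $t_1$ and in the center, as long as $\mathrm{Im}\,z^0$ stays in a compact set. For a $(1,1)$ form $\Theta$ write
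\[
[\Theta]=\begin{pmatrix}\Theta_{i\ov j}&R\,\Theta_{i\ov b}\\ R\,\Theta_{a\ov j}&R^2\Theta_{a\ov b}\end{pmatrix}.
\]
This is the matrix of $R^2\Theta$ in the coordinates $(z',w')$, and also the matrix of $\Theta$ in the coordinates $(z,w/R)$. For $t_1-1\leq t\leq t_1$ and $\vartheta=e^{t_1-t}$, we have
\begin{equation}\label{block}
[\ti\omega]=\begin{pmatrix}(g_\infty)_{i\ov j}&\vartheta R^{-1}(g_1)_{i\ov b}\\ \vartheta R^{-1}(g_1)_{a\ov j}&\vartheta\, G_{a\ov b}\end{pmatrix}+O(R^{-2}).
\end{equation}
Here $g_\infty$ and $g_1$ are the coefficients of $\omega_\infty$ and $\omega_1$, and the remainder is $O(R^{-2})$ with all derivatives in $(z,w,t)$.

\begin{lem}\label{est}
For $t\geq t_0$ the following estimates hold.
\begin{enumerate}
\item[(i)] $|\Psi|\leq C$ and $C^{-1}\ti\omega\leq\omega\leq C\ti\omega$.
\item[(ii)] In the charts \eqref{chart}, all derivatives of $\Psi$ are uniformly bounded on $\cC_2$.
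\item[(iii)] After adding a constant to $\phi_1$, we have $|\Psi|+|\omega-\ti\omega|_{\ti\omega}\leq Ce^{-\mu_0t}$ for some $\mu_0\in(0,\frac12)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $F\leq0$ at a spatial maximum of $\Psi$, and $F\geq0$ at a minimum. Since $e^t\cE=O(e^{-t})$,
\begin{equation}\label{mono}
\max_M\Psi+Ce^{-t}\ \text{ is nonincreasing},\qquad \min_M\Psi-Ce^{-t}\ \text{ is nondecreasing}.
\end{equation}
Thus $|\Psi|\leq C$.

Put $\hat\omega=e^t\ti\omega$, $\check\omega=e^t\omega=\hat\omega+\ddb\Psi$ and $\cD=e^{-t}\de_t$. By \eqref{block}, in the charts \eqref{chart} the metric $\hat\omega$ is uniformly equivalent to the Euclidean metric and is bounded with all derivatives. So Lemma \ref{c2} applies to $\hat\omega$ and $\check\omega$. Moreover $\cD\hat\omega=\omega_\infty-e^{-2t}\ddb u_2$ lies between $-C\hat\omega$ and $C\hat\omega$. By \eqref{psi}, $\cD S\leq\Delta_{\hat\omega}F+C(1+S)$.

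Consider a maximum of $P$ on $M\times[t_0,t']$ at which $t>t_0$ and $S$ is large. There
\[
0\leq(\cD-\Delta_{\check\omega})P\leq C-|\zeta'|F-\tr_{\check\omega}\hat\omega=C-\sum_{k=1}^m\big(|\zeta'|\log\lambda_k+\lambda_k^{-1}\big),
\]
where the $\lambda_k$ are the eigenvalues of $\check\omega$ with respect to $\hat\omega$. Each summand is bounded below, so each $\lambda_k$ is bounded above at this point. Hence $S\leq C$ everywhere. Next,
\[
(\cD-\Delta_{\check\omega})\cD\Psi\geq-C\tr_{\check\omega}\hat\omega-C,\qquad(\cD-\Delta_{\check\omega})\Psi=F+\cE-m+\tr_{\check\omega}\hat\omega .
\]
Take $C_4$ large. At a space-time minimum of $\cD\Psi+C_4\Psi$ with $t>t_0$,
\[
C\geq\tr_{\check\omega}\hat\omega+C_4F\geq me^{-F/m}+C_4F .
\]
So $F$ is bounded below at this point, and hence everywhere. This proves (i). Part (ii) follows from the Evans-Krylov estimates, since in the charts the equation reads $\de_\tau\Psi=e^{t-t_1}(F+\cE)$.

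For (iii), write \eqref{psi} as the linear equation
\[
\de_t\Psi=\int_0^1\Delta_{\nu\omega+(1-\nu)\ti\omega}\Psi\,d\nu+e^t\cE .
\]
Let $\Psi'$ solve the homogeneous linear equation with these coefficients on $M\times[t_1-1,t_1]$, with $\Psi'=\Psi$ at time $t_1-1$. Then $|\Psi-\Psi'|\leq Ce^{-t_1}$. In the coordinates $(z,w/R)$ this equation is uniformly parabolic, by (i) and \eqref{block}. In the same coordinates, a fixed relatively compact domain of $\h^s\times\C^r$ projects onto $M$ for every $R\geq1$.

At a given point at time $t_1-\frac12$, one of the nonnegative solutions $\Psi'-\min\Psi(t_1-1)$ and $\max\Psi(t_1-1)-\Psi'$ is at least $\frac12\osc\Psi(t_1-1)$. Applying the Krylov-Safonov Harnack inequality to it, we get
\[
\osc_M\Psi(t_1)\leq(1-c)\osc_M\Psi(t_1-1)+Ce^{-t_1}
\]
with a uniform $c>0$. By \eqref{mono}, $\Psi$ converges exponentially fast to a constant. Adding this constant to $\phi_1$ changes neither $\ti\omega$ nor $\cE$, and makes the limit zero. Finally, $|\omega-\ti\omega|_{\ti\omega}=|\ddb\Psi|_{\hat\omega}$ decays exponentially, by interpolation with (ii).
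\end{proof}

Part (ii) loses a factor $R$ for each derivative in $z$. We remove this loss by means of Lemma \ref{AL}. Let $Y=[\ddb\Psi]$, and let $\de^I$ denote derivatives in the real and imaginary parts of the original variables $(z,w)$.

\begin{prop}\label{high}
For every $I$ and every $0<\mu<\mu_0$,
\[
\sup_{\cC_1}|\de^I\Psi|+\|\de^IY\|_{C^{1/2}(\cC_1)}\leq C_{I,\mu}\,e^{-\mu t_1}.
\]
\end{prop}

\begin{proof}
Let $A$ be either $[\omega]^{-1}$ or $A([\omega],[\ti\omega])$. In a chart \eqref{chart}, define $\cP=\sa^{kl}\de_k\de_l-\de_\tau$ by
\[
\cP(R^2v)=\tr(A\,[\ddb v])-\de_tv .
\]
By Lemma \ref{est}, $\cP$ is uniformly parabolic, and its coefficients are bounded in $C^{1/2}(\cC_2)$. Let $\sa_0(w')$ be the real coefficient matrix corresponding to the block diagonal matrix
\[
\operatorname{diag}\big(g_\infty(z^0),\,G(z^0,w^0+w')\big)^{-1}.
\]
For a small constant $c$ and $\varrho\leq cR$, formula \eqref{block} and Lemma \ref{est}(iii) give $|\sa-\sa_0|\leq C(c+e^{-\mu_0t_1})$ on $\cC_\varrho$.

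By Proposition \ref{linear} there are functions $\chi^{kl}(w')$, uniformly bounded in $C^2$, for which $\sa_0^{kl}+L\chi^{kl}$ is constant. On functions of $w'$ alone, $L=\sa_0^{kl}\de_k\de_l$. So for any $\eta>0$ we can choose $c$ small and $R_1$ large such that, for large $t_1$, the operator $\cP$ is $\eta$-homogeneous at all scales in $[R_1,cR]$. By Lemma \ref{AL}, if $\tr(A[\ddb v])-\de_tv=f$, then for every $\delta\in(0,1)$
\begin{equation}\label{par}
\big\|[\ddb v]\big\|_{C^{1/2}(\cC_1)}\leq C_\delta R^\delta\Big(\sup_{\cC_{cR}}(|v|+|f|)+\|f\|_{C^{1/2}(\cC_2)}\Big).
\end{equation}
Here $t_1$ must be large in terms of $\delta$. For bounded $t_1$ the proposition is clear.

Take $v=\Psi$ and $A=A([\omega],[\ti\omega])$. Then $f=-e^t\cE$, and \eqref{par} proves the case $|I|=0$.

Now let $|I|\geq1$, and assume the result in all lower orders, for all $\mu<\mu_0$, all centers and all times. For $|I'|=|I|-1$, the Euclidean Laplacian of $\de^{I'}\Psi$ in $(z,w)$ is bounded by $C|\de^{I'}Y|$. The gradient estimate for Poisson's equation therefore gives $|\de^I\Psi|\leq Ce^{-\mu t}$. Equation \eqref{psi} has the form
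\[
\de_t\Psi=\mathcal N([\ti\omega],Y,e^{-t})+e^t\cE,\qquad\mathcal N(B,Y,\varsigma)=\int_0^1\tr\big((B+\nu\varsigma Y)^{-1}Y\big)\,d\nu .
\]
The function $\mathcal N$ is smooth and vanishes for $Y=0$. Its differential in $Y$ is $\tr((B+\varsigma Y)^{-1}\,\cdot\,)$. Applying $\de^I$, we get
\[
\tr\big([\omega]^{-1}[\ddb\,\de^I\Psi]\big)-\de_t\de^I\Psi=-e^t\de^I\cE+f_I .
\]
Every term of $f_I$ is the product of a coefficient which is bounded in $C^{1/2}$ and of one or more entries of matrices $\de^{I'}Y$ with $0\leq|I'|<|I|$. By induction, the right side is $O(e^{-\mu t_1})$ on $\cC_{cR}$ and in $C^{1/2}(\cC_2)$, for every $\mu<\mu_0$. Since $\delta$ is arbitrary, \eqref{par} with $v=\de^I\Psi$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Proposition \ref{high} gives $\|\Psi\|_{C^k(M)}\leq C_ke^{-\mu t}$ for all $k$. With \eqref{ref} and \eqref{psi}, this proves \eqref{main}.

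The Gromov-Hausdorff convergence follows as in \cite{twsurf,zheng}. Let $d_t$ and $d$ be the distance functions of $\omega(t)$ and $g_\phi$. Given $\eta>0$, some ball $B_\varrho\subset\C^r$ has $\eta$-dense image in $X$. By \eqref{main}, each fiber of $p$ has $d_t$-diameter at most $C(\eta+\varrho e^{-t/2})$. So these diameters tend to zero uniformly.

The symmetric tensor associated with $\omega_\infty$ is $\frac12\sum\Phi_{y_iy_j}(dx_i\,dx_j+dy_i\,dy_j)\geq p^*g_\phi$. By \eqref{block} and Lemma \ref{est}(iii), $\omega(t)\geq(1-o(1))\omega_\infty$. Therefore $d_t(\theta,\theta')\geq(1-o(1))\,d(p(\theta),p(\theta'))$ for all $\theta,\theta'\in M$.

Conversely, lift a minimizing geodesic from $p(\theta)$ to $p(\theta')$ to a path starting at $\theta$, keeping $x$ and $w$ constant. By \eqref{main} its $\omega(t)$-length is $d(p(\theta),p(\theta'))+o(1)$, and it ends in the fiber of $\theta'$. Thus the distortion of the surjection $p:(M,d_t)\to(\T^s,d)$ tends to zero.
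\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\omega_\infty=\alpha$ exactly when $\phi$ is constant. By Lemma \ref{baselem} this holds exactly when $h$ is constant, and then $g_\phi=\frac12\sum(d\log y_i)^2$ is flat. The function $h$ depends only on the $\de\ov\de$-class of $\omega_0$. For any Hermitian metric $\omega$, the conformal metric
\[
\Big(\frac{\alpha^s\wedge\beta^r}{\alpha^s\wedge\omega^r}\Big)^{1/r}\omega
\]
satisfies \eqref{lcy} with $u=h=0$. For Gauduchon metrics with $s=r=1$, \cite[Theorem 1.1]{at} provides a solution of \eqref{lcy} with $h$ constant. This proves (i).

Given $\phi$ as in (ii), define $h$ by \eqref{base}. Then $\omega_0=\alpha+e^{h/r}\beta$ satisfies \eqref{lcy} with $u=0$, so its limit is $\alpha+\ddb\phi$. For $s\geq2$, fix a function on $\T^s$ equal to $(y_1-1)^2(y_2-1)$ near $y=(1,\dots,1)$. Let $\phi$ be $\varsigma$ times this function, with $\varsigma>0$ small. At that point $\Phi_{ij}=\delta_{ij}$, and the curvature component $R_{1212}$ of the Hessian metric \eqref{gphi} is a nonzero multiple of
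\[
\sum_k(\Phi_{11k}\Phi_{22k}-\Phi_{12k}^2)=-4\varsigma-4\varsigma^2\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Recall that in holomorphic coordinates the Chern curvature of a metric $g$ is
\begin{equation}\label{curv}
R_{k\ov lp\ov q}=-\de_k\de_{\ov l}g_{p\ov q}+g^{\ov\nu\lambda}\,\de_kg_{p\ov\nu}\,\de_{\ov l}g_{\lambda\ov q}.
\end{equation}
Let $R^G$ be the Chern curvature of $G$ on the leaves. Then
\[
L(\tr G)=-\sum_cG^{\ov ba}R^G_{a\ov bc\ov c}+\sum_cG^{\ov ba}G^{\ov\nu\lambda}\,\de_aG_{c\ov\nu}\,\de_{\ov b}G_{\lambda\ov c}.
\]
The first sum vanishes if $R^G\equiv0$. It also vanishes if $\omega_0$ is K\"ahler on all leaves, since $G$ is then K\"ahler and Ricci-flat. In either case, the strong maximum principle and the density of the leaves show that $\tr G$ is constant on each fiber. Then the second sum vanishes, and $G=G(y)$. Conversely, if $G=G(y)$, then $R^G\equiv0$ and $\omega_0$ is K\"ahler on all leaves. So these three conditions are equivalent.

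Now work at time $t=t_1$ in the coordinates $(z,W)$, where $W=w/R$. The metric has matrix $[\omega]=[\ti\omega]+R^{-2}Y$. By Proposition \ref{high}, $[\omega]$ has the expansion \eqref{block} with $\vartheta=1$, and the remainder is $O(R^{-2})$ with all derivatives in $(z,w)$. Since $\de_W=R\,\de_w$, the remainder has bounded first and second derivatives in $(z,W)$.

By \eqref{curv}, all curvature components are $O(R^2)$, and those with four leaf indices equal $R^2R^G+O(R)$. As $R^2=e^t$, this proves (i).

Suppose that $G=G(y)$. Then all first derivatives of $[\omega]$ in $(z,W)$ are bounded. So are all the second derivatives appearing in \eqref{curv}, with the possible exception of
\[
\frac{\de^2[\omega]_{i\ov c}}{\de W_a\de\ov W_b}=R\,\de_a\de_{\ov b}(g_1)_{i\ov c}+O(1)=-R\,\de_{\ov b}T_{ia\ov c}+O(1)
\]
and their conjugates. Here we used $d\omega_1=d\omega_0$, which gives $T_{ia\ov c}=\de_iG_{a\ov c}-\de_a(g_1)_{i\ov c}$. Hence $\mathcal R(t)$ is comparable to $R=e^{t/2}$ if some $\de_{\ov b}T_{ia\ov c}$ is not identically zero, and is bounded otherwise. Each $T_{ia\ov c}$ is bounded on $\{z\}\times\C^r$, so it is holomorphic in $w$ only if it is independent of $w$. This proves (ii) and (iii).

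Finally let $s=r=1$. The Tricerri metric $4\alpha+\beta$ is $\de\ov\de$-closed. Let $f\not\equiv0$ be a smooth real function, small in $C^1$ and compactly supported in a coordinate ball of $M$. Then
\[
\omega_0=4\alpha+\beta+\ov\de(f\,dz)+\de(f\,d\ov z)
\]
is a Gauduchon metric. In that ball $T_{zw\ov w}=\de_zy-\mn f_{w\ov w}$, which depends on $w$. The leaves are curves, so $\omega_0$ is K\"ahler on them, and we are in case (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{at} D. Angella and V. Tosatti, \emph{Leafwise flat forms on Inoue-Bombieri surfaces}, J. Funct. Anal. 285 (2023); arXiv:2106.16141.
\bibitem{agk} S. Armstrong, A. Gloria and T. Kuusi, \emph{Bounded correctors in almost periodic homogenization}, Arch. Ration. Mech. Anal. 222 (2016); arXiv:1509.08390.
\bibitem{al} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization II: equations in non-divergence form}, Comm. Pure Appl. Math. 42 (1989).
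\bibitem{blocki} Z. B\l ocki, \emph{On uniform estimate in Calabi-Yau theorem}, Sci. China Ser. A 48 (2005), suppl.
\bibitem{cc} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
\bibitem{cy} S.-Y. Cheng and S.-T. Yau, \emph{The real Monge-Amp\`ere equation and affine flat structures}, Proceedings of the 1980 Beijing Symposium on Differential Geometry and Differential Equations, 1982.
\bibitem{chu} J. Chu, \emph{$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry}, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{del} P. Delano\"e, \emph{Remarques sur les vari\'et\'es localement hessiennes}, Osaka J. Math. 26 (1989).
\bibitem{ftwz} S. Fang, V. Tosatti, B. Weinkove and T. Zheng, \emph{Inoue surfaces and the Chern-Ricci flow}, J. Funct. Anal. 271 (2016); arXiv:1501.07578.
\bibitem{fv} E. Fusi and L. Vezzoni, \emph{On the pluriclosed flow on Oeljeklaus-Toma manifolds}, Canad. J. Math. 76 (2024); arXiv:2206.13149.
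\bibitem{gill} M. Gill, \emph{Convergence of the parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}, Comm. Anal. Geom. 19 (2011).
\bibitem{gtz} M. Gross, V. Tosatti and Y. Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. 162 (2013).
\bibitem{kozlov} S. M. Kozlov, \emph{Averaging of differential operators with almost periodic rapidly oscillating coefficients}, Mat. Sb. 107 (1978).
\bibitem{lieb} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem{lin} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986).
\bibitem{ot} K. Oeljeklaus and M. Toma, \emph{Non-K\"ahler compact complex manifolds associated to number fields}, Ann. Inst. Fourier 55 (2005).
\bibitem{pv} G. Papanicolaou and S. R. S. Varadhan, \emph{Diffusions with random coefficients}, in: Statistics and probability: essays in honor of C. R. Rao, North-Holland, 1982.
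\bibitem{ps} D. H. Phong and J. Sturm, \emph{The Dirichlet problem for degenerate complex Monge-Amp\`ere equations}, Comm. Anal. Geom. 18 (2010).
\bibitem{st} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).
\bibitem{twwy} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{twsurf} V. Tosatti and B. Weinkove, \emph{The Chern-Ricci flow on complex surfaces}, Compos. Math. 149 (2013); arXiv:1209.2662.
\bibitem{twjdg} V. Tosatti and B. Weinkove, \emph{On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. 99 (2015); arXiv:1201.0312.
\bibitem{survey} V. Tosatti and B. Weinkove, \emph{The Chern-Ricci flow}, Rend. Lincei Mat. Appl. 33 (2022); arXiv:2107.12928.
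\bibitem{twy} V. Tosatti, B. Weinkove and X. Yang, \emph{Collapsing of the Chern-Ricci flow on elliptic surfaces}, Math. Ann. 362 (2015); arXiv:1302.6545.
\bibitem{zheng} T. Zheng, \emph{The Chern-Ricci flow on Oeljeklaus-Toma manifolds}, Canad. J. Math. 69 (2017); arXiv:1505.07299.
\end{thebibliography}
\end{document}
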